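# Schinzel's problem and simultaneous orderings in global fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb Q$ is the only number field with a sequence of integers whose first $N\mathfrak a$ terms form a complete residue system modulo every nonzero ideal $\mathfrak a$. This answers a question of Browkin and Schinzel from 1969. More generally, a ring of $S$-integers in a global field has such a sequence, or a simultaneous ordering in the sense of Bhargava, if and only if it is a localisation of $\mathbb Z$ or $\mathbb F_q[T]$. Outside the rational fields, the volume of every large $n$-element set exceeds Bhargava's lower bound by a factor $e^{cn^2}$. We also determine the minimal volume asymptotically in every number field.

## 1. Introduction

Let $K$ be a global field, $S$ a finite nonempty set of places containing the archimedean ones, and $R=\mathcal O_{K,S}$. These rings are exactly the finitely generated Dedekind domains that are not fields. Write $N\mathfrak a=|R/\mathfrak a|$. For a function field, $\mathbb F_q$ is the constant field and $g$ is the genus.

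The sequence $0,1,2,\dots$ in $\mathbb Z$ is as evenly distributed as possible modulo all ideals at once. Two problems ask whether other rings have such a sequence.

* A sequence $(a_i)_{i\ge0}$ in $R$ is a **Schinzel sequence** if, for every nonzero ideal $\mathfrak a$, its first $N\mathfrak a$ terms represent all classes modulo $\mathfrak a$. Schinzel's problem, also attributed to Browkin, asks whether $\mathcal O_K$ has one for some number field $K\neq\mathbb Q$.
* It is a **simultaneous ordering** if, for every $n$ and every prime $\mathfrak p$, the choice $x=a_n$ minimises $v_{\mathfrak p}\big(\prod_{i<n}(x-a_i)\big)$. Bhargava [B1, B2] asked when such orderings exist.

A finite set is *almost equidistributed* modulo $\mathfrak a$ if its numbers of elements in any two classes differ by at most one. It is **optimal** if this holds modulo every prime power. For $A\subset R$ with $|A|=n$, put $\operatorname{Vol}(A)=\prod_{x\ne y}(x-y)R$. In terms of Bhargava's factorials,
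$$\log N\operatorname{Vol}(A)\ \ge\ B(n):=2\sum_{k<n}\log N(k!_R),$$
with equality exactly when $A$ is optimal. A sequence is a simultaneous ordering exactly when all its initial segments are optimal [B1, BFS].

### Previous results

Wood [Wo] excluded simultaneous orderings in imaginary quadratic fields. Adam and Cahen [AC] did so in all but finitely many real quadratic fields. Large optimal sets were excluded in $\mathbb Z[i]$ by Volkov and Petrov [VP], and in all imaginary quadratic fields by Byszewski, Frączyk and Szumowicz [BFS].

The strongest result is that of Frączyk and Szumowicz [FS]: for each number field $K\ne\mathbb Q$, the optimal subsets of $\mathcal O_K$ have bounded size. For function fields, Adam [A] treated certain imaginary extensions of $\mathbb F_q(T)$. The problem for general curves is posed in [Sz, §5].

For Schinzel's problem, negative answers are known for quadratic fields (see [Wan, AC]), certain cubic fields [La], and certain pure fields of prime degree [W1]. A ring of integers with a Schinzel sequence must be principal [W2], and even norm-Euclidean (Frisch, see [Sz]). Wantuła [Wan] reports a negative solution by Barsky, which we have not seen. The later literature known to us contains only partial results, and the problem is listed as open in [Sz, Question 5.2].

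### New results

**Theorem 1.** *The following are equivalent.*

1. *$R$ has a Schinzel sequence.*
2. *$R$ has a simultaneous ordering.*
3. *$R$ is a localisation of $\mathbb Z$ or $\mathbb F_q[T]$. That is, $K=\mathbb Q$, or $g=0$ and $S$ contains a place of degree one.*

Any two of the first $n$ terms of a Schinzel sequence differ by an element of norm less than $n$. So the next theorem is a quantitative negative answer to Schinzel's problem, uniform in the field.

**Theorem 2.** *For each $d\ge2$ there are $c_d>0$ and $n_d$ with the following property. Any set of $n\ge n_d$ integers of a number field of degree $d$ contains $x,y$ with $|N(x-y)|\ge(1+c_d)n$.*

**Theorem 3.** *If $K$ is $\mathbb Q$ or a rational function field, then $R$ has arbitrarily large optimal sets. Otherwise there is $c>0$ such that every $A\subset R$ of sufficiently large size $n$ satisfies*
$$\log N\operatorname{Vol}(A)\ge B(n)+cn^2 .$$

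The main theorem of [FS] is the inequality $\log N\operatorname{Vol}(A)>B(n)$ for $R=\mathcal O_K$. The next theorem shows that $n^2$ is the true order of the gap in that case.

On $\mathbb R^{r_1}\times\mathbb C^{r_2}$, let $\|x\|$ be the absolute value of the norm. Let $dx$ be Lebesgue measure, doubled on each complex factor. Define
$$\mu(r_1,r_2)=\inf\Big\{\iint\log\|x-y\|\,f(x)f(y)\,dx\,dy:\ 0\le f\le1,\ \int f\,dx=1\Big\},$$
where the double integral is required to converge absolutely.

**Theorem 4.** *For a number field $K$ of signature $(r_1,r_2)$, this infimum is attained, and*
$$\min_{A\subset\mathcal O_K,\ |A|=n}\log N\operatorname{Vol}(A)=n^2\Big(\log n+\tfrac12\log|\Delta_K|+\mu(r_1,r_2)+o(1)\Big).$$

Theorems 1–4 are unconditional. Our last theorem classifies the large optimal sets in all fields of bounded degree, under the following hypothesis.

$(\mathrm Z_d)$ *There is $\sigma<1$ such that no Dedekind zeta function of degree at most $d$ has a zero with real part greater than $\sigma$.*

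This follows from GRH. After OpenAI's work on the quasi-Riemann hypothesis, it has been announced for all $d$ by Liu [Li, Theorem 17.1] and by Cureton and Thorner (see [BV]). Since these announcements are recent, we keep it as an explicit hypothesis.

**Theorem 5.** *Assume $(\mathrm Z_d)$. There is $n_1(d)$ such that the following holds whenever $[K:\mathbb Q]\le d$ and $n\ge n_1(d)$. An $n$-element set $A\subset\mathcal O_K$ is optimal if and only if $A=a+u\{0,1,\dots,n-1\}$ with $u$ a unit and every prime $p<n$ splits completely in $K$.*

### Method

We take from [FS] the idea of rescaling the sets and passing to a limit measure. There, compactness is proved for optimal sets using linear forms in logarithms. In §3 we prove it for all sets of nearly minimal volume, in every global field, by an elementary argument.

A Schinzel sequence then yields a compact set that tiles with every ideal lattice of a given covolume. We exclude such sets in §4 through the zeros of their Fourier transforms, a classical tool in tiling problems (compare [KL]). In §5 we show that limits of asymptotically optimal sets satisfy an exact identity. For curves of positive genus, that identity is incompatible with the zeros of the zeta function.

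The constants in Theorems 2, 3 and 5 come from compactness and are not explicit.

## 2. Lattices and the local bound

Standard facts about global fields used below are in [We] and [Ro].

Put $s=|S|$ and $V=\prod_{v\in S}K_v$. Absolute values are normalised as in the product formula, so $|a+b|\le4\max(|a|,|b|)$ at every place. Put $\|x\|=\prod_v|x_v|$. Let $m$ be the Haar measure on $V$ for which $R$ has covolume $1$. A *box* is a product of closed balls $\{|x_v-c_v|\le r_v\}$.

A *lattice* will mean a set $L=t\mathfrak a$, with $t\in V^\times$ and $\mathfrak a$ a fractional ideal. The lattices form the locally compact group
$$\mathcal C=(V^\times\times\{\text{fractional ideals}\})/K^\times .$$
The covolume $|L|=\|t\|N\mathfrak a$ maps $\mathcal C$ onto $\Gamma$, where $\Gamma=\mathbb R_{>0}$ for number fields and $\Gamma=q^{\mathbb Z}$ for function fields. Its kernel is compact.

If $0\ne z\in L$, then $z\in V^\times$ and $zL^{-1}$ is an integral ideal. Hence
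$$\log\frac{\|z\|}{|L|}=\sum_{\mathfrak p,\ k\ge1:\ z\in\mathfrak p^kL}\log N\mathfrak p\ \ge0. \tag{2.1}$$

We use three further facts.

**(F1)** A box with radii $r_v$ contains $O(1+\prod r_v/|L|)$ points of any translate of $L$, with a constant depending only on $V$.

Indeed, by (2.1) the box contains at most one point if $\prod r_v<4^{-s}|L|$. In general we subdivide one of its factors.

**(F2)** As $|L|\to0$, the measures $|L|\sum_{x\in b+L}\delta_x$ converge vaguely to $m$, uniformly in $L$ and $b$.

Indeed, $L=\tau L'$ with all coordinates of $\tau$ small and $L'$ in a fixed compact subset of $\mathcal C$. So $L$ has a fundamental domain inside a small neighbourhood of $0$.

**(F3)** The Chebyshev and Mertens estimates give
$$\sum_{N\mathfrak p^k\le X}\log N\mathfrak p\ll X,\qquad \sum_{N\mathfrak p^k\le X}\frac{\log N\mathfrak p}{N\mathfrak p^k}=\log X+O(1).$$
By the prime ideal theorem, as $\varepsilon\to0$ in $\Gamma$, the measures $\varepsilon\sum_{\mathfrak p}\log N\mathfrak p\;\delta_{\varepsilon N\mathfrak p}$ converge vaguely on $\Gamma$ to a measure $\varpi$ of full support. For number fields $\varpi$ is Lebesgue measure. For function fields $\varpi(\{N\})=N\log q$.

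Put $\beta(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part, and define
$$\varphi(x)=2\sum_{j\ge1}(x-j)_+=x^2-x+\beta(x)\quad(x\ge0),\qquad h(M,N)=N\varphi(M/N).$$
The function $\varphi$ is convex and interpolates $x(x-1)$ linearly between integers. The function $h$ is continuous and homogeneous of degree one. It is at most $M^2/N$ and vanishes for $N\ge M$.

If $a_i\in[0,1]$ have finite sum, then
$$\sum_{i\ne j}a_ia_j\ge\varphi\Big(\sum a_i\Big). \tag{2.2}$$
This is Jensen's inequality for $\varphi$, applied to a sum of independent Bernoulli variables with means $a_i$.

Let $w:L\to[0,1]$ have finite support and total mass $W$. Applying (2.2) in each residue class and then using convexity gives
$$c_w(\mathfrak a):=\sum_{x\ne y,\ x-y\in\mathfrak aL}w(x)w(y)\ \ge\ h(W,N\mathfrak a). \tag{2.3}$$
For $w=1_A$, equality holds exactly when $A$ is almost equidistributed in $L/\mathfrak aL$.

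For $A\subset L$ and real $W>0$, define
$$\mathcal E_L(A)=\sum_{x\ne y\in A}\log\frac{\|x-y\|}{|L|},\qquad B(W)=\sum_{\mathfrak p,\,k\ge1}h(W,N\mathfrak p^k)\log N\mathfrak p .$$
Then $\mathcal E_R(A)=\log N\operatorname{Vol}(A)$. The two definitions of $B(n)$ agree, because $v_{\mathfrak p}(i!_R)=\sum_k\lfloor i/N\mathfrak p^k\rfloor$. By (2.1) and (2.3), $\mathcal E_L(A)\ge B(|A|)$. We call $A$ *optimal in $L$* if equality holds.

By (F3), $B'(W)=2W\log W+O(W)$ for almost all $W\ge1$. Hence $B(n)=n^2\log n+O(n^2)$. It also follows that the functions
$$b_\varepsilon(M)=\varepsilon^2B(M/\varepsilon)+M^2\log\varepsilon \tag{2.4}$$
have derivative $2M\log M+O(M)$. They are therefore Lipschitz on compact subsets of $(0,\infty)$, uniformly for small $\varepsilon$.

## 3. Compactness of sets of small volume

Let $A\subset L$ have $n$ elements. A *normalisation* of $A$ is a set $\tilde A=t^{-1}(A-b)$ with $t\in V^\times$ and $b\in V$. It lies in a translate of a lattice of covolume $\varepsilon=|L|/\|t\|$.

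Let $X,Y,Z$ be independent uniform points of $\tilde A$, and put
$$\ell=-\log(n\varepsilon),\qquad p(x)=\sum_v\log^+|x_v|,\qquad P=\mathbb E\,p(X),\qquad H=1+|\ell|+P .$$
By (F1), every box $Q$ with radii $r_v$ satisfies
$$\mathbb P(Y\in Q)\ll n^{-1}+e^{\ell}\prod r_v. \tag{3.1}$$
Put $D_v(x,y)=\log^+(1/|x_v-y_v|)$ for distinct $x,y\in\tilde A$, and $D_v(x,x)=0$. The constants in the next two statements depend only on $V$.

**Lemma 3.1.** *For $u>0$ and $x\in\tilde A$,*
$$\mathbb E\,(D_v(X,Y)-u)_+\ll\frac{P^2}u+\frac Pn+e^{\ell-u/2},\qquad \mathbb E\,D_v(x,Y)\ll H+\frac{p(x)}n .$$

*Proof.* Call $y$ *good* if $p(y)\le u/(2s)$, and let $\gamma(u)$ be the probability that $Y$ is not good. Then $\int_0^\infty\gamma=2sP$ and $\gamma(u)\le2sP/u$.

The good $y$ with $D_v(x,y)>u$ lie in a box whose radii have product at most $e^{-u/2}$. If $x$ is good and such a $y$ exists, then $\varepsilon\le\|x-y\|\le4^se^{-u/2}$, so $1/n\ll e^{\ell-u/2}$. Thus (3.1) gives
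$$\mathbb P\big(D_v(x,Y)>u,\ Y\text{ good}\big)\ll e^{\ell-u/2}+n^{-1}\mathbf 1[u<2s\,p(x)].$$
Using the symmetry between $X$ and $Y$ in the first line, we obtain
$$\mathbb P(D_v(X,Y)>u)\ll\gamma(u)^2+\gamma(u)/n+e^{\ell-u/2},$$
$$\mathbb P(D_v(x,Y)>u)\ll\gamma(u)+\min(1,e^{\ell-u/2})+n^{-1}\mathbf 1[u<2s\,p(x)].$$
Integrating these tail bounds proves the lemma. ∎

**Proposition 3.2.** *Let $\lambda\ge1$, $n\ge n_0(V)$, and $\mathcal E_L(A)\le n^2(\log n+\lambda)$. Then $A$ has a normalisation with $H\ll\lambda$ and $\mathbb P(|Y_v|\le1)\ge\frac34$ for every $v$.*

*Proof.* For each $v$, project $A$ to $K_v$; this projection is injective. Among the closed balls centred at points of $A$ that contain at least $3n/4$ of its points, take one of least radius. Choose $b$ and $t$ so that these become the unit balls. Then
$$\mathbb P(|Y_v|\le1)\ge\tfrac34,\qquad \mathbb P(|Y_v-x_v|<1)\le\tfrac34\quad(x\in\tilde A). \tag{3.2}$$

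Put $D=\sum_v\mathbb E\,D_v(X,Y)$. Fix $0<\kappa\le\frac12$ and let $n$ be large in terms of $\kappa$. We write $\mathrm{err}$ for any quantity bounded in absolute value by $C\kappa H+C_\kappa$, where $C$ does not depend on $\kappa$.

*Step 1: large distances.* If $|Y_v|\le1<|X_v|$, then $|X_v-Y_v|\ge|X_v|/4$. The same holds with $X$ and $Y$ exchanged, and the two events are disjoint. By (3.2),
$$\sum_v\mathbb E\log^+|X_v-Y_v|\ge\tfrac32P-O(1).$$
Also
$$n^{-2}\mathcal E_L(A)=(1-\tfrac1n)(\log n+\ell)+\mathbb E\big[\log\|X-Y\|;\,X\ne Y\big].$$
The hypothesis therefore gives
$$\ell+\tfrac32P-D\le\lambda+\mathrm{err}. \tag{3.3}$$

*Step 2: two samples.* Put $d_v=\min(D_v,H/\kappa)$. Lemma 3.1 with $u=H/\kappa$ gives $D\le\sum_v\mathbb E\,d_v(X,Y)+\mathrm{err}$.

For $x\in\tilde A$ and $\tau\ge0$, the probability $\alpha=\mathbb P(d_v(x,Y)>\tau)$ is at most $\frac34$ by (3.2). So the probability that $d_v(x,Y)$ or $d_v(x,Z)$ exceeds $\tau$ is $\alpha(2-\alpha)\ge\frac54\alpha$. Integrating over $\tau$ gives
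$$\tfrac54D\le\mathbb E\,F_{Y,Z}(X)+\mathrm{err},\qquad F_{y,z}(x):=\sum_v\max\big(d_v(x,y),d_v(x,z)\big). \tag{3.4}$$

*Step 3: counting in boxes.* Fix $y,z$ and write $F=F_{y,z}$. We assign to each $x\in\tilde A$ a box containing it. Put $\delta_v=\max(d_v(x,y),d_v(x,z))$.

* If $\delta_v>0$, take a ball of radius $e^{-\delta_v}$ about $y_v$ or $z_v$ that contains $x_v$.
* If $\delta_v=0$, take the ball of radius $\max(1,|x_v|)$ about $0$.

Round the logarithm of each radius up to a multiple of $\kappa H$. These logarithms then have sum at most $p(x)-F(x)+s\kappa H$.

The points with $p(x)\le H/\kappa^2$ are assigned at most $J=J(\kappa,s)$ different boxes. Call $x$ *exceptional* if $p(x)>H/\kappa^2$, or if its box has probability less than $\kappa^2/J$. The exceptional points have total probability at most $2\kappa^2$, and on them $F(x)-\ell-p(x)\le sH/\kappa+H$.

For every other $x$, (3.1) gives
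$$\kappa^2/J\ll n^{-1}+e^{\ell+p(x)-F(x)+s\kappa H}.$$
Since $n$ is large, this means $F(x)\le\ell+p(x)+\mathrm{err}$. Thus $\mathbb E\,F(X)\le\ell+P+\mathrm{err}$, and (3.4) yields
$$0\le\tfrac54D\le\ell+P+\mathrm{err}. \tag{3.5}$$

*Step 4: conclusion.* Combining (3.3) and (3.5) gives $\frac15(\ell+P)+\frac12P\le\lambda+\mathrm{err}$. By (3.5) we also have $|\ell+P|\le\ell+P+\mathrm{err}$. Therefore
$$H\le1+|\ell+P|+2P\le5\lambda+C\kappa H+C_\kappa .$$
Choose $\kappa$ with $C\kappa\le\frac12$. ∎

Call a measurable $f:V\to[0,1]$ *admissible* if its mass $M=\int f\,dm$ is positive and finite, and the integral
$$I(f)=\iint\log\|x-y\|\,f(x)f(y)\,dm(x)\,dm(y)$$
converges absolutely. Call it *regular* if it is also continuous and compactly supported.

**Lemma 3.3.**

(a) *Let $\tilde A_j$ be normalised sets with $n_j\to\infty$ and $H_j$ bounded. Along a subsequence, $\varepsilon_j\sum_{x\in\tilde A_j}\delta_x$ converges weakly to $f\,dm$, where $f$ is admissible of mass $M=\lim n_j\varepsilon_j$, and*
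$$I(f)\le\liminf\ \varepsilon_j^2\sum_{x\ne y\in\tilde A_j}\log\|x-y\| .$$

(b) *Every admissible $f$ is an $L^1$ limit of regular functions $f_k$ with $I(f_k)\to I(f)$.*

(c) *Let $w_j$ be $[0,1]$-valued functions with finite supports in a fixed compact set. If $\varepsilon_j\to0$ and $\varepsilon_j\sum w_j(x)\delta_x\to f\,dm$ with $f$ regular, then*
$$\limsup\ \varepsilon_j^2\sum_{x\ne y}w_j(x)w_j(y)\log\|x-y\|\le I(f).$$

We call the function $f$ in (a) a *limit density*.

*Proof.* (a) The masses $e^{-\ell_j}$ are bounded above and below, and the bound on $P_j$ gives tightness. By (F2), any weak limit is at most $m$, so it has a density $0\le f\le1$.

By lower semicontinuity $\int pf\,dm<\infty$, so the positive part of $\log|x_v-y_v|$ is integrable against $f(x)f(y)$. The negative part is integrable by truncation and monotone convergence, since Lemma 3.1 bounds $\mathbb E\,D_v(X,Y)$ uniformly in $j$.

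The kernel $\max(\log|x_v-y_v|,-u)$ is continuous and bounded below, so its integral is lower semicontinuous under weak convergence. The diagonal contributes $o(1)$. By Lemma 3.1, the truncation changes the sums by $O(1/u)+o(1)$. Sum over $v$ and let $u\to\infty$.

(b) Restrict $f$ to a large compact set, and then convolve with an approximate identity. In the second step, use that $\log\|x-y\|$ is locally integrable.

(c) Replace the kernel by the larger continuous kernel $\max(\log\|x-y\|,-u)$, pass to the limit, and let $u\to\infty$. ∎

## 4. Extremal sets

Let $M\in\Gamma$. A closed set $U\subset V$ is **$M$-extremal** if $m(U)\ge M$ and, for all $x,y\in U$,
$$\|x-y\|\le M\quad\text{(number fields)},\qquad \|x-y\|\le M/q\quad\text{(function fields)}.$$

Fix a nontrivial character of $\mathbb A_K/K$, let $\psi$ be its restriction to $V$, and put $\hat f(\xi)=\int f(x)\psi(x\xi)\,dm(x)$. The annihilator $R^\perp$ is a fractional ideal, and $L^\perp=L^{-1}R^\perp$. Hence $|L|\,|L^\perp|=\omega$, where $\omega=|R^\perp|$.

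**Lemma 4.1.**

(a) *A closed set $U$ of positive measure on which $\|x-y\|$ is bounded is compact.*

(b) *If $U$ is $M$-extremal, then $m(U)=M$. Moreover $\widehat{1_U}(\xi)=0$ whenever $\|\xi\|=(\omega/M)N\mathfrak a$ for some nonzero integral ideal $\mathfrak a$.*

*Proof.* (a) Take a compact $U_0\subset U$ of positive measure. For small $\eta>0$ and any $x\in V$, the $s$ slabs $\{y:|y_v-x_v|\le\eta\}$ meet $U_0$ in total measure less than $m(U_0)$. So for each $x\in U$ there is $y\in U_0$ with $|x_v-y_v|>\eta$ for all $v$. The bound on $\|x-y\|$ then bounds every $|x_v-y_v|$.

(b) The continuous function $z\mapsto m(U\cap(U+z))$ vanishes for $\|z\|\ge M$. For number fields, the case $\|z\|=M$ follows by continuity.

Let $|L|=M$. By (2.1), the translates of $U$ by $L$ are disjoint up to null sets. Since $m(U)\ge|L|$, we get $m(U)=M$ and $\sum_{z\in L}1_U(x+z)=1$ almost everywhere. Thus $\widehat{1_U}$ vanishes on $L^\perp\setminus\{0\}$. Now choose $L$ with $L^\perp=\xi\mathfrak a^{-1}$, a lattice that contains $\xi$. ∎

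**Proposition 4.2.** *If $K$ is a number field of degree $d\ge2$, there is no extremal set.*

*Proof.* Suppose $U$ is $M$-extremal. It is compact by Lemma 4.1(a). At each finite $v\in S$, fix $\xi_v\neq0$ so small that $\psi_v(\xi_vx_v)=1$ on $U$. For real $\tau$, let $\xi(\tau)$ have these finite coordinates and have all archimedean coordinates equal to $\tau$. Then $\|\xi(\tau)\|=c|\tau|^d$ for a constant $c>0$.

The function $F(\tau)=\widehat{1_U}(\xi(\tau))$ extends to an entire function with $|F(\tau)|\le Me^{C|\tau|}$ and $F(0)=M$. By Jensen's formula it has $O(r)$ zeros in $|\tau|\le r$.

By Lemma 4.1(b), it vanishes at $\tau=(\omega N\mathfrak p/cM)^{1/d}$ for every prime $\mathfrak p$. At most $d$ primes share a norm, so this gives $\gg r^d/\log r$ zeros in $[0,r]$. This is impossible for $d\ge2$. ∎

For the rest of this section $K$ is a function field.

**Lemma 4.3.** *Suppose $K$ has no place of degree one, and let $\rho\ge0$ be an integer. There is an effective divisor of degree $k=\rho+2g-1$ all of whose places have degree greater than $\rho$.*

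*Proof.* Let $N_j$ be the number of $\mathbb F_{q^j}$-points of the curve. Weil's bound is $|N_j-q^j-1|\le2gq^{j/2}$. Since $N_1=0$, we have $g\ge2$.

If $\rho\le1$, any effective divisor of degree $k$ will do. One exists by Riemann–Roch, since there are divisors of every degree and $k\ge g$.

If $\rho\ge2$, then $k\ge2g+1\ge5$, and we find a place of degree $k$. It suffices to show that $N_k>\sum_{j\mid k,\ j<k}N_j$.

* For $k=5,7$, the sum is zero, and $N_k>0$ because $q^{k/2}>k-1\ge2g$.
* For $k=6$ we have $g=2$. If $q\ge3$, then $N_6>23q^3$ and $N_2+N_3\le3q^3$. If $q=2$, then $N_6\ge33$, $N_3\le20$ and $N_2\le12$, the last because $N_2$ is even.
* For $k\ge8$, put $y=q^{k/4}\ge\max(4,k/2)$. Then
$$N_k-\sum_{j\le k/2}N_j>y^4-(k+1)y^2-\tfrac72(k-1)y-\tfrac k2\ge y^4-2y^3-8y^2\ge0 .\qquad∎$$

For $t\in V^\times$, put $[t]=\{x:|x_v|\le|t_v|\text{ for all }v\}$. Choose $t^*$ with $[t]^\perp=[t^*]$. Riemann–Roch gives $m([t])=q^{1-g}\|t\|$. The self-dual measure on $V$ is $m/\sqrt\omega$, so $m([t])\,m([t^*])=\omega$. Hence
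$$\|t\|\,\|t^*\|=\omega q^{2g-2}. \tag{4.1}$$

To *compress* a compact set $U$ at $v$, replace each nonempty fibre in the direction $K_v$ by the closed ball about $0$ whose radius is the diameter of that fibre. This operation preserves compactness and inclusions, and does not decrease measure.

It also does not increase $\max\|x-y\|$. Indeed, any two nonempty fibres $F_1,F_2$ satisfy
$$\max_{a\in F_1,\,b\in F_2}|a-b|\ge\max(\operatorname{diam}F_1,\operatorname{diam}F_2)$$
by the ultrametric inequality.

Let $U^*$ be the result of compressing at all $v\in S$ in a fixed order. After compression at $v$, the set is closed under decreasing $|x_v|$. Later compressions preserve this property, because the fibres concerned are nested. So $U^*$ is *solid*: if $x\in U^*$ and $|y_v|\le|x_v|$ for all $v$, then $y\in U^*$.

**Proposition 4.4.** *If an $M$-extremal set $U$ exists, then $g=0$. If moreover $S$ has no place of degree one, then $U^*$ agrees up to a null set with a box $[t]$ with $\|t\|=M/q$.*

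*Proof.* The set $U^*$ is $M$-extremal. Put $f=1_{U^*}$.

*Expansion in boxes.* Since $R$ has ideals of every large degree, Lemma 4.1 shows that $\hat f(\xi)=0$ for large $\|\xi\|$. Also $\hat f$ is invariant under an open subgroup, because $U^*$ is compact. Translating by that subgroup, we can keep every coordinate of $\xi$ away from $0$. It follows that $\hat f$ has compact support.

So $f$ agrees almost everywhere with a locally constant, compactly supported function of the $|x_v|$. We can therefore write
$$f=\sum c_t1_{[t]}\quad\text{a.e.},$$
a finite sum over distinct boxes with all $c_t\neq0$. Both sides are locally constant on $V^\times$, so they agree everywhere on $V^\times$.

If $[t]$ is maximal among these boxes, then $f(t)=c_t\ne0$. By solidity, all the boxes therefore lie in $U^*$. If $[t]$ is minimal among them, then
$$\hat f(t^*)=c_t\,m([t])\ne0. \tag{4.2}$$

*An obstruction.* Call a place $v$ of $K$ *free for $t$* if $v\notin S$, or if $|x_v|\le|t_v|$ for all $x\in U^*$. We claim:

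$(*)$ If $\hat f(t^*)\ne0$ and $\|t\|=Mq^{-1-\rho}$, then no effective divisor of degree $\rho+2g-1$ is supported on places free for $t$.

Suppose $E$ is such a divisor. By (4.1), $\|t^*\|=(\omega/M)q^{\deg E}$. For each $v\in S$, multiply $t^*_v$ by the $\operatorname{ord}_v(E)$-th power of a uniformiser, and call the result $\xi$. Freeness gives $\hat f(\xi)=\hat f(t^*)\ne0$. But $\|\xi\|=(\omega/M)N\mathfrak a$, where $\mathfrak a$ is the part of $E$ outside $S$. This contradicts Lemma 4.1(b) and proves $(*)$.

Now fix a minimal box $[t]$. Since $0,t\in U^*$, we have $\|t\|=Mq^{-1-\rho}$ with $\rho\ge0$.

Every place $v$ of degree greater than $\rho$ is free for $t$. Otherwise solidity gives a point $x\in U^*$ with $|x_v|>|t_v|$ and all other coordinates zero, and then $\|x-t\|\ge q^{\deg v}\|t\|>M/q$.

*Positive genus.* Suppose $g\ge1$. If $K$ has no place of degree one, then Lemma 4.3 contradicts $(*)$. If $K$ has such a place $v\notin S$, then the divisor $(\rho+2g-1)v$ contradicts $(*)$.

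There remains the case of a place $v\in S$ of degree one. Put $r=\max_{x\in U^*}|x_v|$. Let $f_1$ be the average of $f$ over translations by the ball of radius $r$ in $K_v$. It is a nonzero combination of indicators of boxes $[t']$, each obtained from a box in $U^*$ by enlarging its $v$-radius to $r$.

By solidity, $U^*$ contains the point with $v$-coordinate $-t'_v$ and all other coordinates zero. It also contains the point obtained from $t'$ by setting the $v$-coordinate to zero. Their difference is $t'$, so $\|t'\|\le M/q$.

Take $[t']$ minimal in the expansion of $f_1$. As in (4.2), $\hat f(t'^*)=\hat f_1(t'^*)\ne0$. Since $v$ is free for $t'$, a multiple of $v$ contradicts $(*)$. Hence $g=0$.

*Genus zero.* If $S$ has no place of degree one, then there is such a place outside $S$. So $(*)$, applied to the minimal box $[t]$, forces $\rho=0$. Then $m([t])=M=m(U^*)$, and $[t]\subset U^*$. ∎

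## 5. Asymptotically optimal sets

For admissible $f$, put
$$G_f(z)=\int f(x)f(x+z)\,dm(x),\qquad \theta_f(L)=\sum_{0\ne z\in L}G_f(z).$$
Let $\Theta_f(N)$ be the Haar mean of $\theta_f$ over the compact coset $\{L:|L|=N\}$.

The function $G_f$ is continuous and nonnegative, so $\theta_f$ is lower semicontinuous on $\mathcal C$. For regular $f$, both $\theta_f$ and $\Theta_f$ are continuous. If $f$ has mass $M$, then (2.2) and Jensen's inequality give
$$\theta_f(L)=\int_{V/L}\ \sum_{a\ne b\in x+L}f(a)f(b)\,dm(x)\ \ge\ h(M,|L|). \tag{5.1}$$

**Proposition 5.1.** *Let $A_j\subset L_j$ satisfy $n_j\to\infty$ and $\mathcal E_{L_j}(A_j)=B(n_j)+o(n_j^2)$. Let $f$ be a limit density of these sets, of mass $M$. Then*
$$\theta_f(L)=h(M,|L|)\quad\text{for every lattice }L .$$
*The support $U$ of $f\,dm$ is compact. If $M\in\Gamma$, then $U$ is $M$-extremal.*

*Proof.* Lemma 3.3(a) and the Lipschitz property of (2.4) give
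$$I(f)\le\liminf b_{\varepsilon_j}(M). \tag{5.2}$$

Let $f'$ be any regular function, of mass $M'$, and let $\chi:\Gamma\to[0,1]$ be continuous with compact support. Let $\Lambda$ be any lattice of covolume $\varepsilon=\varepsilon_j$, and put $w=f'|_\Lambda$. By (F2), its mass $W$ satisfies $\varepsilon W=M'+o(1)$. All error terms below are uniform in $\Lambda$.

Expand $\sum_{x\ne y}w(x)w(y)\log(\|x-y\|/\varepsilon)$ by (2.1). By (2.3), it is at least
$$B(W)+\sum_{\mathfrak p}\chi(\varepsilon N\mathfrak p)\big(c_w(\mathfrak p)-h(W,N\mathfrak p)\big)\log N\mathfrak p .$$
Multiplying by $\varepsilon^2$ and using Lemma 3.3(c), we get
$$I(f')+o(1)\ge b_\varepsilon(M')+\varepsilon\sum_{\mathfrak p}\chi(\varepsilon N\mathfrak p)\big(\varepsilon c_w(\mathfrak p)-h(\varepsilon W,\varepsilon N\mathfrak p)\big)\log N\mathfrak p .$$

For the primes that occur here,
$$\varepsilon c_w(\mathfrak p)=\sum_{0\ne z\in\mathfrak p\Lambda}\varepsilon\sum_{x\in\Lambda}f'(x)f'(x+z)=\theta_{f'}(\mathfrak p\Lambda)+o(1).$$
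Indeed, only $O(1)$ values of $z$ contribute, by (F1), and the inner Riemann sums converge uniformly in $z$. The total weight $\varepsilon\sum\chi(\varepsilon N\mathfrak p)\log N\mathfrak p$ is $O(1)$, so these errors sum to $o(1)$.

Now average over all $\Lambda$ of covolume $\varepsilon$. This replaces $\theta_{f'}(\mathfrak p\Lambda)$ by $\Theta_{f'}(\varepsilon N\mathfrak p)$. By (F3),
$$I(f')\ge\limsup b_{\varepsilon_j}(M')+\int\chi(N)\big(\Theta_{f'}(N)-h(M',N)\big)\,d\varpi(N).$$

Let $f'\to f$ as in Lemma 3.3(b). Then $G_{f'}\to G_f$ pointwise. Fatou's lemma, (5.2) and the Lipschitz property give
$$\int\chi(N)\big(\Theta_f(N)-h(M,N)\big)\,d\varpi(N)\le0 .$$
Thus equality holds in (5.1) for almost every $L$. The set where the inequality is strict is open, so it is empty.

Taking $L=zR$ shows that $G_f(z)=0$ whenever $\|z\|\ge M$. Every difference of points of $U$ lies in the closure of $\{G_f>0\}$, and $m(U)\ge M$. The remaining assertions follow, with compactness coming from Lemma 4.1(a). ∎

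**Proposition 5.2.** *Let $K$ be a function field. Suppose that some compactly supported admissible $f$ of mass $M$ satisfies $\theta_f(L)=h(M,|L|)$ for all $L$. Then $g=0$.*

*Proof.* Pairs $(L,z)$ with $0\ne z\in L$ correspond to pairs $(z,\mathfrak b)$ with $z\in V^\times$ and $\mathfrak b=zL^{-1}$ an integral ideal. Unfolding in the manner of Hecke and Tate gives, for $0<|u|<1/q$,
$$\Phi(u):=\sum_{k\in\mathbb Z}h(M,q^{-k})u^k=\sum_k\Theta_f(q^{-k})u^k=c\,Z_R(u)\int_{V^\times}G_f(z)\,u^{-\log_q\|z\|}\,\frac{dm(z)}{\|z\|}.$$
Here $c>0$ is a constant and
$$Z_R(u)=\sum_{\mathfrak b}u^{\deg\mathfrak b}=\frac{\mathcal L(u)\prod_{v\in S}(1-u^{\deg v})}{(1-u)(1-qu)} .$$
Since $G_f$ is bounded and compactly supported, the integral is holomorphic for $0<|u|<1$. So the continuation of $\Phi$ vanishes at the zeros of $\mathcal L$, with at least the same multiplicities.

The polynomial $\mathcal L(u)=1+\dots+q^gu^{2g}$ is real, and by Weil's theorem its zeros lie on $|u|=q^{-1/2}$. Suppose $g\ge1$. Then $\mathcal L$ has a zero $u_0$ that is nonreal or multiple, since otherwise $\mathcal L=1-qu^2$. We show that $\Phi$ has no such zero.

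Replacing $M$ by $qM$ multiplies $\Phi$ by $q/u$, so we may assume $1<M\le q$. Put $a_k=q^{-k}\beta(q^kM)$. This sequence is nonincreasing, because $\beta(qx)\le q\beta(x)$. We have $h(M,q^{-k})=M^2q^k-M+a_k$ for $k\ge0$, and $h(M,q^{-k})=0$ for $k<0$. Therefore
$$(1-u)\Phi(u)=M^2\frac{1-u}{1-qu}-M+a_0-\sum_{k\ge1}(a_{k-1}-a_k)u^k .$$

The divided difference of this function at $u_0,\bar u_0$ vanishes; if $u_0$ is real, we mean the derivative. Hence
$$\frac{M^2(q-1)}{|1-qu_0|^2}\le\sum_{k\ge1}(a_{k-1}-a_k)\,k\,q^{-(k-1)/2}\le(a_0-a_1)+\tfrac32a_1\le\beta(M)+\tfrac1{16}.$$
Here we used $k\,2^{-(k-1)/2}\le\frac32$ and $a_1\le\frac18$.

The left side is at least $M^2\frac{\sqrt q-1}{\sqrt q+1}>M^2/6$. But $M^2/6>\beta(M)+\frac1{16}$. For $M\ge2$ this is clear. For $1<M<2$ it says $\frac76M^2-3M+\frac{31}{16}>0$, and this quadratic has discriminant $-\frac1{24}$. We have reached a contradiction. ∎

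## 6. Proofs of Theorems 1 and 3

**Proof of Theorem 3.** For $K=\mathbb Q$, take intervals of integers. For $g=0$, take the Riemann–Roch space of a large divisor supported on $S$. By Riemann–Roch in genus zero, its map to any $R/\mathfrak a$ is injective or surjective, so it is optimal.

For all other $K$ we prove the stronger statement that $\mathcal E_L(A)\ge B(n)+cn^2$ for every lattice $L$ and every large $A\subset L$. If this fails, there are sets with $n_j\to\infty$ and $\mathcal E_{L_j}(A_j)=B(n_j)+o(n_j^2)$. By Proposition 3.2 and Lemma 3.3 they have a limit density, to which Proposition 5.1 applies. For number fields this contradicts Proposition 4.2. For function fields it contradicts Proposition 5.2. ∎

**Proof of Theorem 1.** Assume (3). In $\mathbb Z$, take $a_n=n$. In $\mathbb F_q[T]$, list $\mathbb F_q=\{c_0=0,c_1,\dots,c_{q-1}\}$ and take $a_n=\sum c_{n_i}T^i$, where $n=\sum n_iq^i$ in base $q$, as in [B1]. In both cases each successive block of $N\mathfrak a$ terms is a complete residue system modulo $\mathfrak a$. This persists under localisation and gives (1) and (2).

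Conversely, assume (1) or (2), and let $A_n$ consist of the first $n$ terms.

In case (1) the terms are distinct, since there are ideals of arbitrarily large norm. Moreover
$$\|a_i-a_j\|<n\qquad(i,j<n). \tag{6.1}$$
Otherwise $a_i$ and $a_j$ would be two of the first $N\mathfrak a$ terms that are congruent modulo $\mathfrak a=(a_i-a_j)$. In case (2), $\mathcal E_R(A_n)=B(n)$. In both cases Proposition 3.2 applies with bounded $\lambda$.

Let $n\to\infty$, through powers of $q$ if $K$ is a function field. Let $f$ be any limit density of the $A_n$, and let $U$ be the support of $f\,dm$. The mass $M=\lim n\varepsilon$ lies in $\Gamma$, and we claim that $U$ is $M$-extremal.

In case (2) this is Proposition 5.1. In case (1), every point of $U$ is a limit of points of $\tilde A_n$. By (6.1), differences in $\tilde A_n$ have norm at most $n\varepsilon$, and at most $n\varepsilon/q$ for function fields. Since $m(U)\ge M$, the claim follows.

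Propositions 4.2 and 4.4 now give $K=\mathbb Q$ or $g=0$.

Finally, suppose that $g=0$ and $S$ has no place of degree one. Use the normalising map of $A_{qn}$ also for its subset $A_n$. This changes $\ell$ by $\log q$ and multiplies $P$ by at most $q$, so $H$ stays bounded.

In the limit we obtain sets $U\subset U'$ that are $M$-extremal and $qM$-extremal respectively. Compression preserves inclusion, so Proposition 4.4 gives boxes $[t]\subset[t']$ with $\|t'\|=q\|t\|$. This requires a place of degree one in $S$, a contradiction. ∎

## 7. Proofs of Theorems 2, 4 and 5

In this section $K$ is a number field and $R=\mathcal O_K$.

**Proof of Theorem 4.** Put $d=[K:\mathbb Q]$. For admissible $f$ of mass $M$, put $J(f)=I(f)/M^2-\log M$. Since $dm=|\Delta_K|^{-1/2}dx$, a dilation shows that
$$\inf J=\tfrac12\log|\Delta_K|+\mu(r_1,r_2).$$
For normalised sets with $n\varepsilon\to M$ we have
$$\frac{\mathcal E_R(A)}{n^2}-\log n=\frac1{n^2}\sum_{x\ne y\in\tilde A}\log\|x-y\|-\log M+o(1). \tag{7.1}$$
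Let $e_n$ be the minimum of the left side over $n$-element sets.

Given a regular $f$ of mass $M$, put $\varepsilon=M/n$. Cut $V$ into cubes whose side tends slowly to zero. In each cube, keep a proportion of the points of $\varepsilon^{1/d}R$ asymptotically equal to the mean of $f$ on that cube. Then add or delete $o(n)$ points in a fixed large ball, so that exactly $n$ remain.

The resulting counting measures, multiplied by $\varepsilon$, converge to $f\,dm$. Lemma 3.3(c) and (7.1) give $\limsup e_n\le J(f)$. By Lemma 3.3(b), $\limsup e_n\le\inf J$.

In particular, Proposition 3.2 applies to the minimising sets. Along a subsequence realising $\liminf e_n$, Lemma 3.3(a) and (7.1) give an admissible $f$ with $J(f)\le\liminf e_n$. So $e_n\to\inf J$, and the infimum is attained. ∎

From now on, constants depend only on $d$, and in the proof of Theorem 5 also on $\sigma$. This includes the constants in Lemma 3.1 and Proposition 3.2, because only finitely many algebras $V$ occur in each degree.

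**Lemma 7.1.** *Let $[K:\mathbb Q]=d\ge2$, and let $A\subset L$ satisfy the hypotheses of Proposition 3.2. Then $\min(n,|\Delta_K|)\le e^{O(\lambda)}$.*

*Proof.* We may assume $n\ge4d$. Normalise $A$ by Proposition 3.2, so that $n\varepsilon=e^{O(\lambda)}$. At least $n/2$ points of $\tilde A$ have $p(x)\le2P$. They lie in a Euclidean ball of radius $e^{O(\lambda)}$, and by (2.1) their mutual distances are $\gg\varepsilon^{1/d}$.

If these points lie in a real affine hyperplane, a packing argument gives $n\le e^{O(\lambda)}n^{(d-1)/d}$. Hence $n\le e^{O(\lambda)}$.

Otherwise, following Blichfeldt, triangulate their convex hull using all of them as vertices. There are at least $n/2-d$ simplices, each of Lebesgue volume $\gg\varepsilon|\Delta_K|^{1/2}$. Comparing with the volume of the ball gives $|\Delta_K|\le e^{O(\lambda)}$. ∎

**Proof of Theorem 2.** If the theorem fails, there are fields $K_j$ of degree $d$ and sets $A_j\subset\mathcal O_{K_j}$ with $n_j\to\infty$ whose differences all have norm at most $(1+o(1))n_j$. Lemma 7.1 with $\lambda=1$ bounds $|\Delta_{K_j}|$. By Hermite's theorem we may assume that $K_j$ is constant.

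As in the proof of Theorem 1, the support of a limit density of the $A_j$ is extremal. This contradicts Proposition 4.2. ∎

**Proof of Theorem 5.** We first record a standard consequence of $(\mathrm Z_d)$. Fix $\sigma'\in(\sigma,1)$, and let $F$ be a number field of degree at most $d$. The truncated explicit formula [IK, Chapter 5] gives
$$\sum_{N\mathfrak p^k\le X}\log N\mathfrak p=X+O\big(X^{\sigma'}\log(16|\Delta_F|)\big).$$
Use this for $X\ge(\log(16|\Delta_F|))^{1/(1-\sigma')}$. Below that point, use the trivial bound
$$\sum_{N\mathfrak p^k\le X}\frac{\log N\mathfrak p}{N\mathfrak p^k}\le d\log X+O(1). \tag{7.2}$$
Partial summation and the bounds on $h$ from §2 show that the function $B$ attached to $F$ satisfies
$$B_F(n)\le n^2\big(\log n+O(\log\log(16|\Delta_F|))\big). \tag{7.3}$$

Now let $A\subset\mathcal O_K$ be optimal, with $n=|A|$ large.

*Step 1: all points are polynomially bounded.* Each class modulo $\mathfrak p^k$ contains at most $\lceil n/N\mathfrak p^k\rceil$ points of $A$. By (7.2), every $x\in A$ therefore satisfies
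$$\sum_{y\ne x}\log|N(x-y)|\ll n\log n .$$
So Proposition 3.2 gives a normalisation with $H\ll\log n$. For each $x\in\tilde A$, Lemma 3.1 then yields
$$O(\log n)\ \ge\ \mathbb E\big[\log\|x-Y\|;\,Y\ne x\big]\ \ge\ \tfrac34p(x)-O\big(H+p(x)/n\big).$$
Hence $p(x)\ll\log n$ for every $x\in\tilde A$.

*Step 2: descent to a field of small discriminant.* Fix $a\ne b$ in $A$. Put $A'=(A-a)/(b-a)$ and $F=\mathbb Q(A')$. For $c\in A$, the multiplicative height of $(c-a)/(b-a)$ is at most
$$\prod_{v\mid\infty}\max(|c-a|_v,|b-a|_v)\le n^{O(1)},$$
by Step 1. The field $F$ is generated by at most $d$ of these ratios. A bounded integer combination of them is a primitive element, of height $n^{O(1)}$. Hence $|\Delta_F|\le n^{O(1)}$.

Let $\mathfrak a$ be the fractional ideal of $F$ generated by $A'$. Then $(b-a)\mathfrak a\subset\mathcal O_K$. Since $A$ is optimal, $\operatorname{Vol}(A)$ divides the volume of every $n$-element subset of $\mathcal O_K$. So at each prime of $F$, the set $A'$ minimises the valuation of the volume among $n$-element subsets of $\mathfrak a$.

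For any single prime, the bounds (2.3) can be attained for all its powers at once. Therefore $A'$ is optimal in $\mathfrak a$.

*Step 3: $F=\mathbb Q$.* Suppose not. Lemma 7.1 and (7.3) give
$$\min(n,|\Delta_F|)\le(\log(16|\Delta_F|))^{O(1)} .$$
Since $|\Delta_F|\le n^{O(1)}$ and $n$ is large, this forces $|\Delta_F|=O(1)$. So $F$ lies in a finite list of fields. For large $n$, this contradicts Theorem 3 in the form for lattices proved in §6.

*Step 4: conclusion.* The set $A'$ now minimises the product of differences in a lattice in $\mathbb Q$, so it consists of consecutive points of that lattice. Thus $A=a_0+u\{0,\dots,n-1\}$. The element $u$ is a unit, because $A$ does not lie in a single class modulo any prime.

It remains to decide when $\{0,\dots,n-1\}$ is optimal in $\mathcal O_K$. It is almost equidistributed modulo all powers of the primes above $p$ if $p\ge n$, or if $p$ splits completely.

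If $p<n$ does not split completely, then for some $\mathfrak p\mid p$ one of the ideals $\mathfrak p,\mathfrak p^2$ contains $p$ and has norm greater than $p$. Modulo that ideal, one class is empty while another contains both $0$ and $p$. So the set is not optimal. ∎
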